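\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\HH}{\overline{H}}
\newcommand{\zn}{Z^{(N)}}
\newcommand{\zd}{Z^{(D)}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}
\title[Reduced $\ell^p$-cohomology in all degrees]{Reduced $\ell^p$-cohomology in all degrees: solvable groups of finite rank and wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov asked whether the reduced $\ell^p$-cohomology of an infinite amenable group vanishes in every degree for all $1<p<\infty$. We give an affirmative answer for all elementary amenable groups with a classifying space of finite type, and in particular for polycyclic groups. We also do so for finitely generated solvable groups of finite rank, for finitely generated amenable linear groups over global fields, and for amenable wreath products $L\wr Q$ in which $L$ is finite or abelian or $Q=\Z^d$.

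In contrast to the case $p=2$, an infinite abelian normal subgroup does not by itself force vanishing. We show this for the fundamental group of a torus bundle over a closed surface.
\end{abstract}
\maketitle

\section{Introduction}
The $\ell^p$-cohomology of a group is a standard invariant of its large scale geometry (see, e.g., \cite{BR1,El,Gr,Pa}). For $p=2$, Cheeger and Gromov \cite{CG} proved that its reduced version vanishes in all degrees if the group is infinite and amenable, or merely has an infinite amenable normal subgroup. Their proof rests on von Neumann dimension, which is not available for other exponents. Gromov asked whether vanishing for amenable groups nevertheless holds for all $1<p<\infty$ \cite[8.A$_1$]{Gr}. This is often called Gromov's conjecture \cite{Te}.

Most subsequent work concerns degree one. There, Tessera \cite{Te} treated groups with controlled F{\o}lner sequences, which include the polycyclic groups, and Gournay \cite{Go1,Go2} treated Liouville groups, lamplighters and the range $p\leq 2$ (see \cite{CT,MV,Th} as well). In all degrees, vanishing is known in the presence of an infinite centre or of infinitely many finite conjugacy classes \cite{Gr,Ka}, which covers virtually nilpotent groups. Beyond this, and apart from low dimensional cases which Poincar\'e duality reduces to degree one, we know of no vanishing theorem in all degrees for discrete amenable groups. The results in higher degree of Pansu \cite{Pa} and of Bourdon and R\'emy \cite{BR1,BR2} are mainly directed at semisimple and non-unimodular solvable Lie groups. We therefore consider three questions:

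\begin{itemize}
\item[(Q-1)] Does the conjecture hold in all degrees for polycyclic groups and, more generally, for elementary amenable groups with a classifying space of finite type?
\item[(Q-2)] Does it hold in all degrees for lamplighter groups, which have no such classifying space?
\item[(Q-3)] Does an infinite amenable normal subgroup of a finitely generated group force vanishing in all degrees, as it does for $p=2$?
\end{itemize}

The answers are yes, yes and no. The finiteness assumption in (Q-1) is the one under which simplicial $\ell^p$-cohomology is defined in all degrees, cf.\ \cite{Gr,MV}. In that setting the conjecture is thus settled for the whole elementary amenable class. We do not decide it for arbitrary amenable groups.

\smallskip

Our Dirichlet and Neumann terminology follows the work of Haeseler, Keller, Lenz and Wojciechowski \cite{HKLW} on graph Laplacians. They compare the Dirichlet form, obtained by closing the finitely supported functions, with the Neumann form, defined by finiteness of the energy. Testing against finitely supported functions identifies the gap between the two with a space of solutions of a formal equation, so that equality becomes a Liouville theorem \cite[Theorem 3.6, Corollary 4.3]{HKLW}. In Section~\ref{Framework}, we describe reduced cohomology as a gap of this kind. The formal equation is now $\partial z=0$, and the task is to show that its solutions in $\ell^q$ cannot distinguish the two spaces (Proposition~\ref{duality}).

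\smallskip

Question (Q-1) is the topic of Sections~\ref{Criterion} and~\ref{Rank}. A central element acts at bounded distance from the identity. We show that it is enough to have finitely many families of maps, each of which is at bounded distance from the identity on one member of a finite cover (Theorem~\ref{criterion}). For an abelian normal subgroup of finite rank with solvable action, such a cover is supplied by the product formula for global fields. This gives Theorem~\ref{main-rank} and the answer to (Q-1) in Corollary~\ref{classes}.

\smallskip

We turn to (Q-2) in Sections~\ref{Lamps} and~\ref{Wreath}. Using subcritical percolation, we prove that every cycle of a graph becomes negligible once unused lamps are attached to the graph (Theorem~\ref{lamps}). We then find room for such lamps inside a wreath product (Theorem~\ref{main-wreath}). The result applies, for instance, to $\Z/2\Z\wr Q$ and $\Z\wr Q$ for every infinite finitely generated amenable $Q$.

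\smallskip

Finally, Appendix~\ref{Counter} answers (Q-3). It shows that the solvability assumption in Theorem~\ref{main-rank} cannot be dropped.

\section{Framework and basic results}\label{Framework}
We fix $1<p,q<\infty$ with $1/p+1/q=1$ and use real coefficients. A \textit{space} is a connected graph $X$ of bounded degree with its path metric. Closed balls are denoted by $B(x,r)$. A finitely generated group is regarded as a space by means of a Cayley graph with edges $\{x,xs\}$.

A \textit{$k$-simplex} is any tuple $(x_0,\ldots,x_k)\in X^{k+1}$, and $\Delta^k_r$ is the set of $k$-simplices of diameter at most $r$. A \textit{$k$-chain of scale $r$} is an element of $\ell^q(\Delta^k_r)$, and $C_k$ is the space of $k$-chains of arbitrary scale. The boundary operator
$$\partial(x_0,\ldots,x_k)=\sum_{i=0}^k(-1)^i(x_0,\ldots,\widehat{x_i},\ldots,x_k),$$
with $\partial=0$ on $C_0$, is bounded at each scale. Chains with $\partial z=0$ are \textit{cycles}. Two cycles are \textit{homologous} if their difference is the boundary of a chain.

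Let $C^k$ be the Fr\'echet space of functions on $X^{k+1}$ whose restriction to each $\Delta^k_r$ lies in $\ell^p$. Its dual is $C_k$, and the finitely supported functions are dense in it. Let $d$ be the transpose of $\partial$. In degree $k$ we set
$$\zn:=\{w\in C^k: dw=0\},\qquad \zd:=\overline{\{du: u \mbox{ finitely supported}\}}\subseteq C^k,$$
with $\zd=\{0\}$ for $k=0$. For $k\geq1$ and $o\in X$, every $w\in\zn$ equals $du$ for $u=w(o,\cdot)$. So $\zn$ consists of the differentials of all functions of finite energy, while $\zd$ carries a Dirichlet condition at infinity. The \textit{reduced $\ell^p$-cohomology} is
$$\HH^k_p(X):=\zn/\zd.$$

For a finitely generated group $\Gamma$, this is the reduced cohomology of $\Gamma$ with coefficients in $\ell^p(\Gamma)$. It agrees with the simplicial definition whenever the latter applies, and it is a quasi-isometry invariant (see \cite{El} and \cite[Section 3]{BR1}). In particular, it does not change on passing to a subgroup of finite index or to the quotient by a finite normal subgroup.

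\begin{definition}
A cycle $z\in C_k$ is called negligible if $\langle w,z\rangle=0$ for all $w\in\zn$.
\end{definition}

The negligible cycles form a vector space which contains all boundaries. A weak limit in a fixed $\ell^q(\Delta^k_r)$ of negligible cycles is negligible.

The following is the counterpart of the criterion of \cite{HKLW}. Such a duality is also well known for differential forms, see \cite{Pa}.

\begin{prop}\label{duality}
Let $X$ be a space and $k\geq0$. Then, the following assertions are equivalent:
\begin{itemize}
\item[(i)] $\zd=\zn$, i.e., $\HH^k_p(X)=\{0\}$.
\item[(ii)] Every solution of $\partial z=0$ in $C_k$ is negligible.
\end{itemize}
\end{prop}
\begin{proof}
For finitely supported $u$ we have $\langle du,z\rangle=\langle u,\partial z\rangle$. Hence, the annihilator of $\zd$ in $C_k$ is the space of cycles. As $\zd$ is a closed subspace of $\zn$, the Hahn--Banach theorem gives the equivalence.
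\end{proof}

We will move chains by maps and by averages of maps. A \textit{kernel} $P$ from $X$ to a space $X'$ assigns to each $x\in X$ a finitely supported probability measure $P(x)$ on $X'$ such that
\begin{itemize}
\item $\sup_{x'}\sum_x P(x)(x')<\infty$,
\item for each $r$, the union of the supports of $P(x)$ and $P(y)$ has uniformly bounded diameter as long as $d(x,y)\leq r$.
\end{itemize}
It acts on simplices by $P(x_0,\ldots,x_k):=P(x_0)\otimes\cdots\otimes P(x_k)$. An injective Lipschitz map $\ph$ is a kernel via $x\mapsto\delta_{\ph(x)}$, and it preserves the norm of chains. For two kernels $P,P'$ we have the usual \textit{prism operator}
$$h(x_0,\ldots,x_k):=\sum_{i=0}^k(-1)^iP(x_0)\otimes\cdots\otimes P(x_i)\otimes P'(x_i)\otimes\cdots\otimes P'(x_k).$$

\begin{lemma}\label{kernels}
Let $P,P'$ be kernels from $X$ to $X'$.

(a) For each $r$ there is $r'$ such that $P$ maps chains of scale $r$ boundedly to chains of scale $r'$. It commutes with $\partial$ and maps negligible cycles to negligible cycles.

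(b) Let $a$ be a chain. Assume that the distance between the supports of $P(x)$ and $P'(x)$ is bounded as $x$ runs through the vertices occurring in $a$. Then, $ha$ and $h\partial a$ are chains and
$$P'a-Pa=\partial ha+h\partial a.$$
\end{lemma}
\begin{proof}
(a) The image of each simplex has mass one. The total mass received by $(x_0',\ldots,x_k')$ from $\Delta^k_r$ is at most $\sum_xP(x)(x_0')\,|B(x,r)|^k$, which is uniformly bounded. So the Schur test gives boundedness. As each $P(x)$ has mass one, $P$ commutes with deleting a vertex and thus with $\partial$. Its transpose therefore maps $\zn(X')$ to $\zn(X)$, which gives the last claim.

(b) The assumption bounds the scale of $ha$ and $h\partial a$, and the same Schur test bounds their norms. On a single simplex the formula is the standard prism identity. It extends to $a$ by continuity.
\end{proof}

\section{Maps close to the identity on part of a space}\label{Criterion}
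This section contains a vanishing criterion for a space with a finite cover. Its first half adapts the familiar argument from Lusternik--Schnirelmann theory that a product vanishes if each factor vanishes on one member of a cover.

\begin{lemma}\label{product}
Let $X=U_1\cup\cdots\cup U_m$ be a space. Let $\ph_1,\ldots,\ph_m\colon X\to X$ be injective Lipschitz maps with
\begin{equation}\label{adapted}
\ph_j(U_i)\subseteq U_i\quad\mbox{and}\quad\sup_{x\in U_j}d(x,\ph_j(x))<\infty\qquad\mbox{for all } i,j.
\end{equation}
Then, $(1-\ph_m)\cdots(1-\ph_1)z$ is a boundary for every cycle $z$.
\end{lemma}
\begin{proof}
Say that a chain is \textit{near} $U\subseteq X$ if the vertices occurring in it lie in a bounded neighborhood of $U$. Only the zero chain is near the empty set. Put $V_j:=U_{j+1}\cup\cdots\cup U_m$. We show by induction that $(1-\ph_j)\cdots(1-\ph_1)z$ is homologous to a cycle near $V_j$. For $j=0$ there is nothing to show, and $j=m$ is the assertion.

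Let $z'$ be a cycle near $V_{j-1}=U_j\cup V_j$. Sorting simplices by their first vertex, we write $z'=a+b$ with $a$ near $U_j$ and $b$ near $V_j$. Since $\ph_j$ is Lipschitz, its displacement is bounded on each bounded neighborhood of $U_j$. So Lemma~\ref{kernels}(b) applies to $a$, the identity and $\ph_j$, and gives
$$(1-\ph_j)z'=-\partial ha-h\partial a+(1-\ph_j)b.$$
The chains $b$ and $\partial a=-\partial b$ are near $V_j$. As $\ph_j$ is Lipschitz and maps $V_j$ into itself, $h\partial a$ and $(1-\ph_j)b$ are near $V_j$ as well. Since $1-\ph_j$ maps boundaries to boundaries, this completes the induction.
\end{proof}

\begin{theorem}\label{criterion} (Vanishing criterion)
Let $X=U_1\cup\cdots\cup U_m$ be a space and $o\in X$. For $n\in\N$, let $\ph_{1,n},\ldots,\ph_{m,n}\colon X\to X$ be injective maps satisfying \eqref{adapted}. Assume that
\begin{itemize}
\item[(T1)] the maps $\ph_{j,n}$ have a common Lipschitz constant,
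\item[(T2)] $d(o,\ph_{j_l,n}\circ\cdots\circ\ph_{j_1,n}(o))\to\infty$ as $n\to\infty$, whenever $l\geq1$ and $j_1<\cdots<j_l$.
\end{itemize}
Then, $\HH^k_p(X)=\{0\}$ for all $k\geq0$.
\end{theorem}
\begin{proof}
Let $z$ be a cycle. By Lemma~\ref{product}, the cycles $z_n:=(1-\ph_{m,n})\cdots(1-\ph_{1,n})z$ are negligible. The difference $z_n-z$ is a sum of $2^m-1$ terms $\pm\psi_nz$, with $\psi_n$ a composition as in (T2). Each $\psi_nz$ has the same norm as $z$ and, by (T1), a scale independent of $n$. By (T1) and (T2), the images under $\psi_n$ of a given finite set eventually leave every finite set. Approximating $z$ in norm by finitely supported chains, we see that $\psi_nz\to0$ weakly. Thus, $z_n\to z$ weakly at a fixed scale and $z$ is negligible. Now apply Proposition~\ref{duality}.
\end{proof}

The bound in \eqref{adapted} is allowed to depend on $n$. The case $m=1$ is the argument of \cite{Gr,Ka}, which we record for later use.

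\begin{coro}\label{FC}
If a finitely generated group $\Gamma$ has infinitely many elements with finite conjugacy class, then $\HH^k_p(\Gamma)=\{0\}$ for all $k\geq 0$.
\end{coro}
\begin{proof}
Left translation by such an element $g$ is an isometry. It moves $x$ by the word length of $x^{-1}gx$, which is bounded in $x$. So Theorem~\ref{criterion} applies with $m=1$.
\end{proof}

\section{Solvable groups of finite rank}\label{Rank}
Here, we construct the maps required by Theorem~\ref{criterion} from an abelian normal subgroup and answer (Q-1).

A \textit{global field} $\K$ is a finite extension of $\Q$ or of the rational function field in one variable over a finite field. Let $R\subseteq\K$ be a finitely generated ring with field of fractions $\K$. Let $S$ consist of the archimedean places of $\K$ and of those places at which some generator of $R$ is not integral. This set is finite and non-empty. The integral closure of $R$ is the ring $\mathcal{O}_S$ of $S$-integers. By finiteness of normalization it is a finite $R$-module. Hence, $c\,\mathcal{O}_S\subseteq R$ for some $c\neq0$, and $R$ has finite index in $\mathcal{O}_S$. Two classical facts on $\mathcal{O}_S$ (see, e.g., \cite{We}) therefore carry over to $R$:
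\begin{itemize}
\item $R$ is discrete and cocompact in the product of completions $\K_S:=\prod_{v\in S}\K_v$.
\item $\prod_{v\in S}|a|_v=1$ for every unit $a$ of $R$ (product formula).
\end{itemize}

\begin{prop}\label{arithmetic}
Let $\Gamma$ be a finitely generated group and $R$ be as above. Assume that there are an injective homomorphism $\nu\colon(R,+)\to\Gamma$ and a homomorphism $\chi\colon\Gamma\to R^\times$ with
$$x\,\nu(a)\,x^{-1}=\nu(\chi(x)a)\qquad\mbox{for all }x\in\Gamma,\ a\in R.$$
Then, $\HH^k_p(\Gamma)=\{0\}$ for all $k\geq0$.
\end{prop}
\begin{proof}
By cocompactness there are a compact set $D\subseteq\K_S$ and a rounding map $[\,\cdot\,]\colon\K_S\to R$ with $y-[y]\in D$ for all $y$. For $u\in\K_S$ define
$$\ph_u\colon\Gamma\to\Gamma,\qquad\ph_u(x):=x\,\nu([\chi(x)^{-1}u]).$$
As $\nu(R)$ is abelian, $\chi=1$ on $\nu(R)$. So, on each coset of $\nu(R)$, the map $\ph_u$ is right multiplication by a fixed element of $\nu(R)$. In particular, $\ph_u$ is bijective and $\chi\circ\ph_u=\chi$.

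For a generator $s$ of $\Gamma$ and $y:=\chi(x)^{-1}u$ we have
$$\ph_u(x)^{-1}\ph_u(xs)=\nu\big(\chi(s)[\chi(s)^{-1}y]-[y]\big)\,s.$$
The argument of $\nu$ lies in $R\cap(D-\chi(s)D)$. This is a finite set which depends neither on $x$ nor on $u$. Hence, all $\ph_u$ have a common Lipschitz constant.

By the product formula, the sets
$$U_v:=\{x\in\Gamma:|\chi(x)|_v\geq1\},\qquad v\in S,$$
cover $\Gamma$. They are preserved by every $\ph_u$. If $u$ lies in the factor $\K_v$ of $\K_S$, then $\chi(x)^{-1}u$ stays in a compact set for $x\in U_v$. So $[\chi(x)^{-1}u]$ takes finitely many values there, and $\ph_u$ has bounded displacement on $U_v$.

Now, choose $u_{v,n}$ in the factor $\K_v$ with $|u_{v,n}|_v\to\infty$ and put $\ph_{v,n}:=\ph_{u_{v,n}}$. We have verified \eqref{adapted} and (T1). For non-empty $J\subseteq S$, the composition of the $\ph_{v,n}$, $v\in J$, maps the neutral element to $\nu(\sum_{v\in J}[u_{v,n}])$. This sum differs by a bounded amount from $\sum_{v\in J}u_{v,n}$, which leaves every compact subset of $\K_S$. This gives (T2), and Theorem~\ref{criterion} applies.
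\end{proof}

\textbf{Remark.} For solvable Baumslag--Solitar groups, the $\ph_u$ are discretized translations of the model spaces of Farb and Mosher \cite{FM}. In degree one, contracted subgroups were used to prove vanishing by Cornulier and Tessera \cite{CT}.

\bigskip

We can now prove the main result of this section.

\begin{theorem}\label{main-rank}
Let $\Gamma$ be a finitely generated group with an infinite abelian normal subgroup $N$. Assume that $N$ embeds into $\K^d$, for a global field $\K$, in such a way that conjugation is given by a homomorphism $\Gamma\to GL_d(\K)$ with virtually solvable image. Then, $\HH^k_p(\Gamma)=\{0\}$ for all $k\geq0$ and $1<p<\infty$.
\end{theorem}
\begin{proof}
By the Lie--Kolchin--Mal'cev theorem \cite{Weh}, a virtually solvable linear group has a subgroup of finite index which is triangular over the algebraic closure. Passing to a subgroup of finite index in $\Gamma$ and to a finite extension of $\K$, we may thus assume that $\Gamma$ preserves the flag $\{0\}\subset\K\subset\cdots\subset\K^d$.

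The groups $N_i:=N\cap\K^i$ are then normal in $\Gamma$. Take the least $i$ for which $N_i$ is infinite, and divide $\Gamma$ by the finite group $N_{i-1}$. This reduces the theorem to the case $d=1$, in which $\Gamma$ acts on $N\subseteq\K$ by a character $\chi\colon\Gamma\to\K^\times$.

Let $R$ be the subring of $\K$ generated by $\chi(\Gamma)$. It is finitely generated. If $R$ is finite, then the kernel of $\chi$ has finite index in $\Gamma$ and contains $N$ in its centre, so Corollary~\ref{FC} applies. If $R$ is infinite, then its field of fractions is an infinite subfield of $\K$ and hence a global field. For any non-zero $b\in N$, Proposition~\ref{arithmetic} then applies with $\nu(a):=ab$.
\end{proof}

A group has \textit{finite rank} if there is a number $d$ such that each of its finitely generated subgroups can be generated by $d$ elements. Polycyclic groups and solvable Baumslag--Solitar groups are examples. Recall also that a group with a classifying space having finitely many cells in each dimension is of type $FP_\infty$.

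\begin{coro}\label{classes}
Let $\Gamma$ be an infinite finitely generated group of one of the following kinds:
\begin{itemize}
\item[(a)] elementary amenable and of type $FP_\infty$,
\item[(b)] virtually solvable and of finite rank,
\item[(c)] amenable and linear over a global field.
\end{itemize}
Then, $\HH^k_p(\Gamma)=\{0\}$ for all $k\geq0$ and $1<p<\infty$.
\end{coro}
\begin{proof}
(a) An elementary amenable group of type $FP_\infty$ has a subgroup of finite index which is torsion-free, solvable and of finite Hirsch length (Kropholler \cite{Kr} with Hillman and Linnell \cite{HL}, see also \cite{KMN}). The last non-trivial term $N$ of the derived series of this subgroup embeds into the finite dimensional space $N\otimes\Q$. So Theorem~\ref{main-rank} applies with $\K=\Q$.

(b) We may assume that $\Gamma$ is solvable. Let $N$ be the last infinite term of its derived series. After dividing by the next term, $N$ is abelian of finite rank. If its torsion subgroup $T$ is finite, we divide by $T$ and conclude as in (a). Otherwise, we note that $T$ has only finitely many elements of each order. These have finite conjugacy classes in $\Gamma$, and Corollary~\ref{FC} applies.

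(c) By the Tits alternative \cite{Ti}, $\Gamma$ is virtually solvable. As above, we may assume that it consists of upper triangular matrices in $GL_d(\K)$. Let $\Gamma_i$ be the normal subgroup of unipotent elements whose first $i-1$ superdiagonals vanish. If $\Gamma_1$ is finite, we apply Corollary~\ref{FC} to the infinite abelian group $\Gamma/\Gamma_1$. Otherwise, take the largest $i$ for which $\Gamma_i$ is infinite. The $i$-th superdiagonal embeds $\Gamma_i/\Gamma_{i+1}$ into $\K^{d-i}$, and conjugation acts diagonally. So Theorem~\ref{main-rank} applies to $\Gamma/\Gamma_{i+1}$.
\end{proof}

\section{Attaching lamps to a space}\label{Lamps}
The cover of the previous section came from finitely many places. For a group such as $\Z/2\Z\wr\Z^2$ we need another mechanism. In this section, we cut a cycle into localized pieces along the boundaries of percolation clusters. The projections which describe these clusters were used by Lehner, Neuhauser and Woess \cite{LNW} to compute spectra of lamplighter walks.

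\bigskip

Let $Q$ be an infinite finitely generated group and $F$ a non-trivial finite cyclic group. A \textit{space over $Q$} is a space $Y$ with a map $\pi\colon Y\to Q$ such that $\pi(B(y,1))=B(\pi y,1)$ for all $y$. For a simplex $\sigma=(y_0,\ldots,y_k)$ we write $\pi\sigma:=\pi y_0$.

For $A\subseteq Q$, let $\Lambda_A$ be the group of finitely supported maps $A\to F$. The space $Y[A]$ has vertex set $\Lambda_A\times Y$. Its edges join $(\eta,y)$ to $(\eta,y')$ if $y,y'$ are neighbors, and $(\eta,y)$ to $(\eta',y)$ if $\eta,\eta'$ differ exactly at $\pi y$. We identify $Y$ with $\{0\}\times Y$.

For finite $S\subseteq Q$, let $E_S$ be the operator on $\ell^q(\Lambda_A)$ which averages over the translations by $\Lambda_{S\cap A}$. These operators are contractions with
\begin{equation}\label{average}
E_SE_T=E_{S\cup T},\qquad\|E_S\delta_\eta\|_q=|F|^{-|S\cap A|/p}.
\end{equation}
A chain on $Y[A]$ is \textit{horizontal} if $\eta$ is constant on each simplex in its support. We write such a chain as $z=\sum_\sigma\sigma\otimes z_\sigma$, with $\sigma$ a simplex of $Y$ and $z_\sigma\in\ell^q(\Lambda_A)$. The $E_S$ act on the coefficients $z_\sigma$ and commute with $\partial$.

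\begin{definition}
A horizontal chain $z$ of scale $r$ is called a relative cycle of scale $r$ if $E_{B(\pi\tau,r)}(\partial z)_\tau=0$ for all $\tau$.
\end{definition}

A relative cycle of scale $r$ is also one of any larger scale. For $W\in\N$, let $P_W(\eta,y)$ be the uniform distribution on $(\eta+\Lambda_{A\cap B(\pi y,W)})\times\{y\}$. This is a kernel on $Y[A]$ at bounded distance from the identity. By Lemma~\ref{kernels}(b), every cycle $c$ is homologous to $P_Wc$.

If $S\subseteq B(\pi y,W)$, then $P_W(\eta,y)$ does not change when an element of $\Lambda_{S\cap A}$ is added to $\eta$. Therefore,
\begin{equation}\label{absorb}
P_W(\sigma\otimes f)=P_W(\sigma\otimes E_Sf)\quad\mbox{if $S\subseteq B(\pi y,W)$ for all vertices $y$ of $\sigma$.}
\end{equation}
For the same reason, \eqref{absorb} holds for the prism operator of $P_W$ and $P_{W'}$ whenever $W'\geq W$.

\begin{lemma}\label{relative}
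Let $z$ be a relative cycle of scale $r$ on $Y[A]$ and $W\geq2r$.

(a) The chain $P_Wz$ is a cycle, and it is homologous to $P_{W'}z$ for all $W'\geq W$.

(b) If $A$ is infinite and $\{\pi\sigma:z_\sigma\neq0\}$ is finite, then $P_Wz$ is negligible.
\end{lemma}
\begin{proof}
(a) By \eqref{absorb} with $S=B(\pi\tau,r)$, both $P_W$ and the prism operator $h$ of $P_W,P_{W'}$ annihilate $\partial z$. Hence, $\partial P_Wz=0$ and $P_{W'}z-P_Wz=\partial hz$.

(b) For finite $S\subseteq Q$, the chain $z-E_Sz$ is a relative cycle of scale $r$. By the assumption on $z$ and \eqref{absorb}, we have $P_{W'}(z-E_Sz)=0$ for large $W'$. So $P_W(z-E_Sz)$ is a boundary by (a). As $S$ exhausts $Q$, the contractions $E_S$ tend to zero strongly by \eqref{average}. Thus, these boundaries converge to $P_Wz$ in norm at a fixed scale.
\end{proof}

We call $A\subseteq Q$ a \textit{net} if every point of $Q$ lies within a fixed distance of $A$.

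\begin{theorem}\label{lamps}
Let $Y$ be a space over $Q$ and $A\subseteq Q$ a net. Then, every cycle of $Y$ is negligible as a cycle of $Y[A]$.
\end{theorem}
\begin{proof}
Let $c=\sum_\sigma c_\sigma\sigma$ be a cycle of scale $r$ on $Y$. On $Y[A]$ it is the horizontal cycle $z=c\otimes\delta_0$.

\smallskip

\textit{Choice of cells.} For an integer $R\geq2r$ choose a maximal family $(x_i)$ in $Q$ with mutual distances greater than $2R$. Partition $Q$ into cells $Q_i$ with $B(x_i,R)\subseteq Q_i\subseteq B(x_i,2R)$. Call $i\neq j$ adjacent if $Q_i$ and $Q_j$ have distance at most $R$. With $V(R)$ the cardinality of a ball of radius $R$, each $i$ has at most
$$D:=V(6R)/V(R)$$
neighbors. If every point is within distance $r_0\leq R$ of $A$, then $|A\cap Q_i|\geq V(R-r_0)/V(r_0)\geq V(R)/V(r_0)^2$. So, with $E_i:=E_{Q_i}$, \eqref{average} gives
$$\|E_i\delta_0\|_q\leq\eps:=2^{-V(R)/(pV(r_0)^2)}.$$
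If $V(R)/R$ is bounded, then so is $D$, because $V(R)\geq R$. Otherwise, we use that $D$ grows at most exponentially in $R$. In either case we can fix $R$ such that $3D^2\eps\leq1/2$.

\smallskip

\textit{Cluster expansion.} For a non-empty finite connected set $C$ of indices, let $C^+$ be the set of indices outside $C$ which are adjacent to $C$, and put
$$f_C:=\prod_{i\in C}E_i\prod_{j\in C^+}(1-E_j)\,\delta_0.$$
This is a tensor product over the cells. Hence, $\|f_C\|_q\leq\eps^{|C|}(1+\eps)^{D|C|}\leq(3\eps)^{|C|}$. By traversing a spanning tree, one sees that at most $D^{2n}$ connected sets of size $n$ contain a given $i$. Thus,
\begin{equation}\label{summable}
\sum_{C\ni i}\|f_C\|_q\leq\sum_{n\geq1}(3D^2\eps)^n\leq1.
\end{equation}
Under the Fourier transform of $\Lambda_A$, the vector $\delta_0$ becomes the constant $1$ on the dual group. The $E_i$ become multiplications by the indicators of independent events, each of Haar probability $|F|^{-|A\cap Q_i|}\leq\eps$. Call $i$ open if its event occurs. Then, $f_C$ becomes the indicator of the event that $C$ is an open cluster. Since $D\eps<1$, there is almost surely no infinite open path. Therefore,
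\begin{equation}\label{expansion}
E_i\delta_0=\sum_{C\ni i}f_C
\end{equation}
in $\ell^2$, hence pointwise, and by \eqref{summable} also in $\ell^q$.

\smallskip

\textit{Cutting the cycle.} Let $i(\sigma)$ be the index of the cell containing $\pi\sigma$. Let $c^C$ be the restriction of $c$ to the simplices with $i(\sigma)\in C$. By \eqref{summable}, \eqref{expansion} and dominated convergence,
\begin{equation}\label{cut}
z=\sum_\sigma c_\sigma\,\sigma\otimes(1-E_{i(\sigma)})\delta_0+\sum_Cc^C\otimes f_C,
\end{equation}
with convergence in norm.

We claim that $c^C\otimes f_C$ is a relative cycle of scale $5R$. Suppose that $(\partial c^C)_\tau\neq0$. As $\partial c=0$, the simplex $\tau$ is a face of simplices $\sigma,\sigma'$ in the support of $c$ with $i(\sigma)\in C$ and $j:=i(\sigma')\notin C$. Since $d(\pi\sigma,\pi\sigma')\leq2r\leq R$, we have $j\in C^+$, and so $E_jf_C=0$. As $Q_j\subseteq B(\pi\tau,5R)$, the claim follows.

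Now, apply $P_W$ with $W=10R$ to \eqref{cut}. The first sum is annihilated by \eqref{absorb}. Each term of the second sum becomes a negligible cycle by Lemma~\ref{relative}(b). So $P_Wz$ is negligible, and so is the homologous cycle $z$.
\end{proof}

\section{Wreath products}\label{Wreath}
We now answer (Q-2). Elements of $L\wr Q$ are pairs $(g,x)$ of a finitely supported map $g\colon Q\to L$ and a position $x\in Q$. In the usual Cayley graph, an edge either moves $x$ to a neighbor or multiplies $g(x)$ by a generator of $L$. With $\pi(g,x):=x$, this is a space over $Q$.

To use Theorem~\ref{lamps}, we have to free a net of lamps from a given cycle. If the lamp group or the base can be stretched, this is done by a map. For finite lamps, we modify the cycle near each point of a sparse net.

\begin{prop}\label{finite-lamps}
Let $F$ be a non-trivial finite group and $Q$ an infinite finitely generated group. Then, $\HH^k_p(F\wr Q)=\{0\}$ for all $k\geq2$.
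\end{prop}
\begin{proof}
If all non-trivial elements of $F$ are used as generators, the Cayley graph depends only on $|F|$. So we may assume that $F$ is cyclic, and the graph is $X=Q[Q]$. Let $c$ be a $k$-cycle of integer scale $r\geq1$ on $X$ and put $W:=12r$.

\smallskip

\textit{Passing to a relative cycle.} Define a bounded operator $\kappa$ on chains of scale $r$ by
$$\kappa((\eta_0,y_0),\ldots,(\eta_l,y_l)):=(y_0,\ldots,y_l)\otimes\delta_{\eta_0},$$
and set $z:=\kappa c$. In a simplex of diameter at most $r$, the difference $\eta_i-\eta_0$ is supported in $B(y_i,r)$. Hence, $P_Wz=P_Wc$. Moreover, $\partial\kappa-\kappa\partial$ maps such a simplex to $(y_1,\ldots,y_l)\otimes(\delta_{\eta_0}-\delta_{\eta_1})$, whose coefficient is annihilated by $E_{B(y_1,r)}$. So $z$ is a relative cycle of scale $r$. Put $b:=\partial z$.

\smallskip

\textit{Freeing a net.} Let $A\subseteq Q$ be a maximal set with mutual distances greater than $10r$. For $a\in A$ set
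$$G_a:=E_{B(a,5r)\setminus\{a\}},\qquad b^a:=\sum_{d(\pi\tau,a)\leq r}\tau\otimes G_ab_\tau.$$
Since $z$ is a relative cycle, we have $E_{\{a\}}b^a=0$, and $G_ab_\tau=0$ whenever $r<d(\pi\tau,a)\leq4r$. So the cycle $G_ab$ is the sum of $b^a$, whose vertices lie over $B(a,2r)$, and a chain whose vertices lie over the complement of $B(a,3r)$. It follows that $\partial b^a=0$.

Let $a*b^a$ be obtained by putting $a$ in front of each simplex $\tau$ of $b^a$. As $k\geq2$, we have $\partial(a*b^a)=b^a-a*\partial b^a=b^a$. The $b^a$ have disjoint supports and the $G_a$ are contractions, so
$$z':=z-\sum_{a\in A}a*b^a$$
is a horizontal chain of scale $2r$. By \eqref{absorb} with $S=\{a\}$, we have $P_Wz'=P_Wz$.

The coefficient $(\partial z')_\tau$ equals $(1-G_a)b_\tau$ if $d(\pi\tau,a)\leq r$ for some $a\in A$, and it equals $b_\tau$ otherwise. In both cases
\begin{equation}\label{free}
E_{B(\pi\tau,6r)\setminus A}(\partial z')_\tau=0.
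\end{equation}

\textit{Conclusion.} For $\xi\in\Lambda_A$, let $z^\xi$ be the restriction of $z'$ to the configurations which agree with $\xi$ on $A$. This restriction commutes with $\partial$ and with the operator in \eqref{free}. So each $z^\xi$ satisfies \eqref{free}, and $z'=\sum_\xi z^\xi$ in norm.

Let $Y:=Q[Q\setminus A]$, so that $X=Y[A]$, and let $P'_W$ be the averaging kernel of $Q[Q\setminus A]$. By \eqref{free}, $z^0$ is a relative cycle of scale $6r$ on $Q[Q\setminus A]$. Thus, $P'_Wz^0$ is a cycle of $Y$ by Lemma~\ref{relative}(a), and it is negligible in $X$ by Theorem~\ref{lamps}. Hence, $P_Wz^0=P_WP'_Wz^0$ is negligible.

Translation by $\xi$ is an automorphism of $X$ which commutes with $P_W$ and preserves \eqref{free}. So every $P_Wz^\xi$ is negligible. Therefore, $P_Wc=\sum_\xi P_Wz^\xi$ is negligible, and so is $c$.
\end{proof}

\begin{theorem}\label{main-wreath}
Let $L$ be a non-trivial and $Q$ an infinite finitely generated group. Assume one of the following:
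\begin{itemize}
\item[(a)] $L$ is finite and $Q$ is amenable,
\item[(b)] $L$ has $\Z$ as a direct factor,
\item[(c)] $Q=\Z^d$.
\end{itemize}
Then, $\HH^k_p(L\wr Q)=\{0\}$ for all $k\geq0$ and $1<p<\infty$.
\end{theorem}
\begin{proof}
(a) The case $k\geq2$ is Proposition~\ref{finite-lamps}, and $k=0$ is clear as the group is infinite. For $k=1$, Gournay \cite{Go2} proved vanishing whenever the base is infinite and both base and lamp graph have at most two ends. This applies, as amenable groups have at most two ends.

\smallskip

For (b) and (c), let $\Gamma:=L\wr Q$ and $F:=\Z/2\Z$, identified with $\{0,1\}$. We construct nets $A_n\subseteq Q$ and injective $3$-Lipschitz maps $\iota_n\colon\Gamma[A_n]\to\Gamma$ such that each $\gamma\in\Gamma$ satisfies $\iota_n(0,\gamma)=\gamma$ for large $n$. This suffices. Indeed, if $z$ is a cycle of scale $r$ on $\Gamma$, then $\iota_nz$ is negligible by Theorem~\ref{lamps} and Lemma~\ref{kernels}(a). As $\iota_n$ preserves norms and eventually fixes each finitely supported chain of $\Gamma$, we have $\iota_nz\to z$ in norm at scale $3r$.

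(b) Let $L=M\times\Z$ with a product generating set, and let $A_n$ be the complement of the ball of radius $n$ about the neutral element of $Q$. We obtain $\iota_n(\eta,(g,x))$ from $(g,x)$ by replacing, for each $a\in A_n$, the $\Z$-coordinate $t$ of $g(a)$ by $2t+\eta(a)$. This map has the required properties.

(c) Let $A_n:=\Z^d\setminus[-n,n]^d$. Let $\theta\colon\Z^d\to\Z^d$ act on each coordinate by $t\mapsto t$ for $|t|\leq n$ and $t\mapsto2t-n\,\mathrm{sgn}(t)$ otherwise. For $a\in A_n$, let $i$ be the first index with $|a_i|>n$ and put $\theta'(a):=\theta(a)-\mathrm{sgn}(a_i)e_i$. Exactly one coordinate of $\theta'(a)$, the $i$-th, takes a value which is skipped by the stretching. So $\theta$ and $\theta'$ are injective and have disjoint images.

Fix a generator $s\neq1$ of $L$ and set $\iota_n(\eta,(g,x)):=(g',\theta(x))$. Here, $g'(\theta(y))=g(y)$ for $y\in\Z^d$, $g'(\theta'(a))=s^{\eta(a)}$ for $a\in A_n$, and $g'$ is trivial elsewhere. As $\theta$ is $2$-Lipschitz and $\theta'(a)$ is a neighbor of $\theta(a)$, this map has the required properties.
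\end{proof}

\textbf{Remarks.} (a) Parts (a) and (b) together cover all non-trivial finitely generated abelian $L$ over amenable $Q$. The group $Q$ there, and the group $L$ in (c), need not be elementary amenable.

(b) Our arguments do not cover all finitely generated metabelian groups, nor Grigorchuk's group. These seem to be the natural next cases of Gromov's question in degrees $k\geq2$.

\appendix
\section{A counterexample}\label{Counter}
We show here that the theorem of Cheeger and Gromov on amenable normal subgroups does not extend to all $p$. The method of pairing two explicit closed forms is that of Pansu \cite{Pa}, see also \cite{BR2}.

\begin{theorem}
There is a closed aspherical $6$-manifold with fundamental group $\Gamma=\Z^4\rtimes\Lambda$, where $\Lambda$ is a surface group, such that $\HH^2_p(\Gamma)\neq\{0\}$ for $4<p<5$.
\end{theorem}
\begin{proof}
Let $\mathcal{O}\subset M_2(\R)$ be an order in an indefinite quaternion division algebra over $\Q$. Let $\Lambda$ be a torsion-free subgroup of finite index in its group of units of norm one. Then, $\Lambda$ is a cocompact lattice in $SL_2(\R)$, see \cite[Chapter 5]{Kat}. So $\Gamma:=\mathcal{O}\rtimes\Lambda$, with $\Lambda$ acting by left multiplication, acts freely, properly and cocompactly on
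$$M:=(M_2(\R)\rtimes SL_2(\R))/SO(2)\cong\R^6.$$
Hence, $\HH^2_p(\Gamma)$ is the reduced de Rham $L^p$-cohomology of $M$ in degree two (see the appendix of \cite{BR2}). As $M$ is complete, a closed $4$-form in $L^q$ pairs to zero with $d\theta$ whenever $\theta,d\theta\in L^p$. It thus suffices to find a closed $2$-form $\alpha\in L^p$ and a closed $4$-form $\omega\in L^q$ with $\int_M\alpha\wedge\omega\neq0$.

We identify $M$ with the group of pairs $(v,g)$, where $v$ has the columns $(z_i-x_iy,x_i)^T$, $i=1,2$, and $g=\left(\begin{smallmatrix}1&-y\\0&1\end{smallmatrix}\right)\mathrm{diag}(e^{-t},e^t)$. With $\tau_i:=dz_i-x_i\,dy$, the forms
$$dt,\quad e^{2t}dy,\quad e^{-t}dx_i,\quad e^t\tau_i$$
are left invariant. Up to a bi-Lipschitz change of metric, we may take them to be orthonormal. Then, $|dy|=e^{-2t}$, $|dx_i|=e^t$, $|\tau_i|=e^{-t}$, and the volume is $e^{2t}$ times Lebesgue measure.

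Fix an even $\rho\in C_c^\infty(-1,1)$ with $0\leq\rho\leq1$ and $\rho=1$ on $[-\frac12,\frac12]$. Fix a smooth $\chi(t)$ which is $0$ for $t\leq0$ and $1$ for $t\geq1$. All estimates below refer to $t\geq0$.

\smallskip

\textit{The form $\alpha$.} Let $f(z):=\rho'(z_1)\rho(z_2/4)$. For $y_0\in\R$ put $s:=y_0-y$, $\lambda:=\rho(e^ts)$ and
$$\beta_{y_0}:=\lambda\sum_if_i\,dx_i+\frac fs\,d\lambda.$$
Here, $f$ and its partial derivatives $f_i,f_{ij}$ are evaluated at $z+sx$. From $d(z_i+sx_i)=\tau_i+s\,dx_i$ we get
$$d\beta_{y_0}=\lambda\sum_{i,j}f_{ij}\,\tau_j\wedge dx_i-d\lambda\wedge\Big(\frac1s\sum_if_i\tau_i+\frac f{s^2}\,dy\Big).$$
The form $d\lambda$ is bounded, and $|s|\geq e^{-t}/2$ on its support. So $d\beta_{y_0}$ is uniformly bounded, and it vanishes unless $|s|\leq e^{-t}$ and $|z+sx|\leq5$. For $\beta:=\int\rho(y_0/4)\beta_{y_0}\,dy_0$ this gives
$$|d\beta|\leq Ce^{-t}\,1_{\{|y|\leq5\}}\,\Phi(z,e^{-t}x),\qquad\Phi(z,x):=\int_{-1}^11_{\{|z+\sigma x|\leq5\}}\,d\sigma.$$
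The same bound holds for $|\beta|$ if $t\leq1$. We have $\Phi\leq C(1+|x|)^{-1}$, and $\Phi(\cdot,x)$ is supported on a set of area at most $C(1+|x|)$. Thus, $\Phi\in L^p(\R^4)$ for $p>3$. Hence, $\alpha:=d(\chi\beta)$ satisfies
$$\|\alpha\|_p^p\leq C\int_0^\infty e^{(4-p)t}\,dt<\infty\qquad\mbox{for }p>4.$$

\textit{The form $\omega$.} Let $m:=\rho(y)\rho(z_1)$, with derivatives $m_y,m_z,m_{zz}$ in $y$ and $z_1$. Put $\mu:=\rho(e^{-2t}x_1)$ and $\gamma:=\mu\,m_z\,dy+(m/x_1)\,d\mu$. From $dm=m_z\tau_1+(m_y+x_1m_z)\,dy$ we get
$$d\gamma=\mu\,m_{zz}\,\tau_1\wedge dy-d\mu\wedge\Big(\frac{m_z\tau_1+m_y\,dy}{x_1}-\frac m{x_1^2}\,dx_1\Big).$$
The form $d\mu$ is bounded, and $|x_1|\geq e^{2t}/2$ on its support. So $|d\gamma|\leq Ce^{-3t}$. The form
$$\omega:=d(\chi\gamma)\wedge\rho(e^{-t}x_2)\,d(e^{-t}x_2)\wedge\rho(z_2)\,dz_2$$
is a product of closed forms. It is supported where $t\geq0$, $|y|,|z_1|,|z_2|\leq1$, $|x_1|\leq e^{2t}$ and $|x_2|\leq e^t$. There, $|d(e^{-t}x_2)|\leq2$ and $|dz_2|\leq2e^{-t}$. So $|\omega|\leq Ce^{-4t}$ and
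$$\|\omega\|_q^q\leq C\int_0^\infty e^{(5-4q)t}\,dt<\infty\qquad\mbox{for $q>5/4$, i.e., for $p<5$.}$$

\textit{The pairing.} The support of $\omega$ meets $\{t\leq T\}$ in a compact set. By Stokes' theorem,
$$\int_M\alpha\wedge\omega=\pm\lim_{T\to\infty}\int_{\{t=T\}}\beta\wedge\omega.$$
On $\{t=T\}$, the product $\beta_{y_0}\wedge\omega$ has two terms. One contains $f\,m_z\,d\lambda\wedge d\mu$. On its support $|sx_1|\geq e^T/4$, while $|z_1|\leq1$ and $|z_1+sx_1|\leq1$. So it vanishes for large $T$.

The other term contains $\lambda f_1\mu\,m_{zz}$. On its support $|y_0|\leq2$ and $|z_2+sx_2|\leq2$, so the two factors $\rho(\cdot/4)$ equal $1$. Put $K(a):=\int\rho''(z_1+a)\rho''(z_1)\,dz_1$, and substitute $s=e^{-2T}\sigma$ and $x_1=e^{2T}u$. We obtain
$$\int_{\{t=T\}}\beta\wedge\omega=\pm\Big(\int\rho\Big)^3\int\rho(e^{-T}\sigma)J(\sigma)\,d\sigma,$$
where
$$J(\sigma):=\int\rho(u)K(\sigma u)\,du=\frac1{2\pi}\int\widehat K(\xi)\,\widehat\rho(\sigma\xi)\,d\xi.$$
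Here, $\widehat K(\xi)=\xi^4|\widehat\rho(\xi)|^2$. By Fubini's theorem, $J$ is integrable and
$$\int J(\sigma)\,d\sigma=\rho(0)\int|\xi|^3|\widehat\rho(\xi)|^2\,d\xi>0.$$
Dominated convergence now gives $\int_M\alpha\wedge\omega\neq0$.
\end{proof}

\begin{thebibliography}{HKLW}
\bibitem[BR1]{BR1} M.~Bourdon, B.~R\'emy, \textit{Quasi-isometric invariance of continuous group $L^p$-cohomology, and first applications to vanishings}, arXiv:1803.09284.
\bibitem[BR2]{BR2} M.~Bourdon, B.~R\'emy, \textit{Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups}, arXiv:2109.07579.
\bibitem[CG]{CG} J.~Cheeger, M.~Gromov, \textit{$L_2$-cohomology and group cohomology}, Topology 25 (1986), 189--215.
\bibitem[CT]{CT} Y.~Cornulier, R.~Tessera, \textit{Contracting automorphisms and $L^p$-cohomology in degree one}, arXiv:0908.2603.
\bibitem[El]{El} G.~Elek, \textit{Coarse cohomology and $\ell_p$-cohomology}, $K$-Theory 13 (1998), 1--22.
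\bibitem[FM]{FM} B.~Farb, L.~Mosher, \textit{A rigidity theorem for the solvable Baumslag--Solitar groups}, Invent. Math. 131 (1998), 419--451.
\bibitem[Go1]{Go1} A.~Gournay, \textit{Boundary values, random walks and $\ell^p$-cohomology in degree one}, arXiv:1303.4091.
\bibitem[Go2]{Go2} A.~Gournay, \textit{Harmonic functions with finite $p$-energy on lamplighter graphs are constant}, C. R. Math. Acad. Sci. Paris 354 (2016).
\bibitem[Gr]{Gr} M.~Gromov, \textit{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.
\bibitem[HKLW]{HKLW} S.~Haeseler, M.~Keller, D.~Lenz, R.~Wojciechowski, \textit{Laplacians on infinite graphs: Dirichlet and Neumann boundary conditions}, J. Spectr. Theory 2 (2012), 397--432.
\bibitem[HL]{HL} J.~A.~Hillman, P.~A.~Linnell, \textit{Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable}, J. Austral. Math. Soc. Ser. A 52 (1992), 237--241.
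\bibitem[Ka]{Ka} E.~Kappos, \textit{$\ell^p$-cohomology for groups of type $FP_n$}, preprint.
\bibitem[Kat]{Kat} S.~Katok, \textit{Fuchsian groups}, University of Chicago Press, 1992.
\bibitem[Kr]{Kr} P.~H.~Kropholler, \textit{On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra 90 (1993), 55--67.
\bibitem[KMN]{KMN} P.~H.~Kropholler, C.~Mart\'{\i}nez-P\'erez, B.~E.~A.~Nucinkis, \textit{Cohomological finiteness conditions for elementary amenable groups}, J. Reine Angew. Math. 637 (2009), 49--62.
\bibitem[LNW]{LNW} F.~Lehner, M.~Neuhauser, W.~Woess, \textit{On the spectrum of lamplighter groups and percolation clusters}, Math. Ann. 342 (2008), 69--89.
\bibitem[MV]{MV} F.~Martin, A.~Valette, \textit{On the first $L^p$-cohomology of discrete groups}, Groups Geom. Dyn. 1 (2007), 81--100.
\bibitem[Pa]{Pa} P.~Pansu, \textit{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. 83 (2008), 327--357.
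\bibitem[Te]{Te} R.~Tessera, \textit{Vanishing of the first reduced cohomology with values in an $L^p$-representation}, arXiv:math/0611001.
\bibitem[Th]{Th} A.~Thom, \textit{Sublinear growth of $1$-cocycles and uniform convexity}, arXiv:2603.22049.
\bibitem[Ti]{Ti} J.~Tits, \textit{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.
\bibitem[Weh]{Weh} B.~A.~F.~Wehrfritz, \textit{Infinite linear groups}, Springer, 1973.
\bibitem[We]{We} A.~Weil, \textit{Basic number theory}, Springer, 1967.
\end{thebibliography}
\end{document}
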